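\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\sing}{\mathfrak S}
\newcommand{\mean}{\mathfrak M}
\newcommand{\sumstar}{\sideset{}{^{*}}\sum}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The exceptional set for sums of a prime and a square}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P32 (primary), 11N36, 11L40 (secondary)}
\keywords{Hardy--Littlewood problem, exceptional set, Gauss sums, large values of Dirichlet polynomials}

\begin{abstract}
Hardy and Littlewood conjectured that every large integer is either a square or the sum of a prime and a square. The squares account for $(1+o(1))X^{1/2}$ integers up to $X$ that are not such sums.

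We prove that there are $O(X^{9/17+\epsilon})$ such integers in all, where $9/17=0.529\ldots$. The earlier exponent was $0.982$. We also prove the conjectured asymptotic formula for the number of representations with $O(X^{11/20+\epsilon})$ exceptions. The proofs use the recent theorem that Dirichlet L-functions have a common zero-free half-plane, but the exponents do not depend on its width.
\end{abstract}

\maketitle

\section{Introduction}

In \cite[Conjecture H]{HL}, Hardy and Littlewood considered the number $R(n)$ of integers $m\geq1$ for which $n-m^2$ is prime. They predicted that, as $n\to\infty$ through non-squares,
\begin{equation}\label{HL}
R(n)\sim\sing(n)\frac{\sqrt n}{\log n},\qquad \sing(n)=\prod_{p>2}\left(1-\frac{1}{p-1}\leg np\right).
\end{equation}
Let $E(X)$ be the number of $n\leq X$ with $R(n)=0$. If $k^2=p+m^2$, then $p=2k-1$. Hence almost all squares are counted, and
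\begin{equation}\label{lower}
E(X)\geq(1+o(1))X^{1/2}.
\end{equation}

Davenport and Heilbronn \cite{DH} showed that $E(X)=o(X)$, and Miech \cite{Mie} proved \eqref{HL} with $O(X(\log X)^{-A})$ exceptions. A bound $E(X)\ll X^{1-\delta}$ was obtained by A.~I.~Vinogradov \cite{Vin} and by Br\"unner, Perelli and Pintz \cite{BPP}. Wang \cite{Wan} reached the exponent $0.99$ and Li \cite{Li} the exponent $0.982$, which is the best that we know of. Under the generalized Riemann hypothesis, Mikawa \cite{Mik} showed that \eqref{lower} is sharp up to a power of $\log X$.

Our main result comes within $0.03$ of the exponent in \eqref{lower}.

\begin{theorem}\label{main}
Let $\epsilon>0$. Then $R(n)\gg\sing(n)\sqrt n/\log n>0$ for all but $O(X^{9/17+\epsilon})$ non-squares $n\leq X$. In particular,
\[
E(X)\ll X^{9/17+\epsilon}.
\]
\end{theorem}

With a slightly larger exceptional set, we obtain the asymptotic formula.

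\begin{theorem}\label{asymp}
Let $\epsilon,\eta>0$. Then all but $O_{\epsilon,\eta}(X^{11/20+\epsilon})$ non-squares $n\leq X$ satisfy
\[
\left|R(n)-\sing(n)\frac{\sqrt n}{\log n}\right|\leq\eta\,\sing(n)\frac{\sqrt n}{\log n}.
\]
\end{theorem}

We do not reach the exponent $1/2$. Apart from classical results, the proofs have one input, from the recent preprint \cite{OAI}: no Dirichlet L-function vanishes for $\re(s)>7/8$. A second proof, with $11/12$ in place of $7/8$, is given in \cite{OAI2}. Any constant less than $1$ would give the same theorems. We use this result only to save a small power in individual character sums. The exponents come from averaging over characters.

\smallskip

Our strategy is to apply the circle method with major arcs whose denominators go almost up to $X^{1/2}$. We bound the error from these arcs on average over the putative exceptional set, rather than over all $n$. Any power saving over the large sieve is then enough. The inequality behind this is elementary, and is of the kind that underlies the $\ell^p$-improving estimates for the squares of Han, Lacey and Yang \cite{HLY}.

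To get the saving, we expand in Gauss sums of possibly non-primitive characters. Long variables are shortened by Poisson summation. Short variables are treated by large value estimates, as in the work of Harman \cite{Har} and of Matom\"aki and Radziwi\l\l\ \cite{MR} on short intervals. This proves Theorem \ref{asymp}, whose exponent corresponds to the zero density exponent $20/9$ for characters of varying modulus (see \cite{HB79}). For Theorem \ref{main}, we replace the primes by a minorant built from Linnik's identity. The idea of bounding the intractable terms of this identity by a sieve is taken from Heath-Brown \cite{HB88}.

\section{Preliminaries}

Throughout, $X$ is large and $0<\epsilon<10^{-3}$ is fixed. We denote by $\epsilon_0$ a positive number that is chosen last, small in terms of all other fixed parameters. We write $A\lessapprox B$ if $A\ll X^{O(\epsilon_0)}B$, where the constant in the exponent does not depend on $\epsilon_0$. The letter $\delta$ denotes a positive constant, independent of $\epsilon_0$, that may change between statements. A star on a sum restricts it to primitive characters or to reduced residues.

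We write $e(x)=e^{2\pi ix}$, and $*$ for Dirichlet convolution. For a finitely supported function $F$ on the positive integers, we put
\[
\widehat F(\alpha)=\sum_vF(v)e(\alpha v),\qquad S(F,\chi)=\sum_vF(v)\chi(v).
\]

\begin{theorem}[\cite{OAI}]\label{QRH}
Let $\Theta=7/8$. No Dirichlet L-function has a zero with $\re(s)>\Theta$.
\end{theorem}

Let $\chi$ be a non-principal character modulo $q$. The explicit formula and the Borel--Carath\'eodory argument, applied as under the Riemann hypothesis (see \cite[Chapter 13]{MV}), give
\begin{equation}\label{primes}
\sum_{p\leq x}\chi(p)\ll x^\Theta\log^2(qx)\qquad(x\geq2),
\end{equation}
and $1/L(s,\chi)\ll(q|s|)^{\epsilon_0}$ for $\re(s)\geq\Theta+\epsilon_0$.

\begin{lemma}\label{series}
Let $n\in[X,2X]$ be a non-square. Then
\begin{equation}\label{product}
\sing(n)=(1+o(1))\prod_{2<p\leq X^{1/10}}\left(1-\frac1{p-1}\leg np\right)\gg\frac1{\log X}.
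\end{equation}
Moreover, for $1\leq K\leq X$,
\[
\sum_{\substack{k\leq K\\k\ \mathrm{odd}}}\frac{\mu(k)}{\phi(k)}\leg nk-\sing(n)\lessapprox K^{\Theta-1}.
\]
\end{lemma}

\begin{proof}
The character $\chi=\leg{4n}{\cdot}$ is non-principal, so \eqref{product} follows from \eqref{primes} and Mertens' theorem. We have $\sum_k\mu(k)\chi(k)\phi(k)^{-1}k^{-s}=H(s)/L(1+s,\chi)$, where the Euler product $H(s)$ converges absolutely and is $O(1)$ for $\re(s)\geq-1/2$. The value at $s=0$ is $\sing(n)$. Now apply Perron's formula and shift the integral to $\re(s)=\Theta-1+\epsilon_0$.
\end{proof}

Let $F$ be supported on $[1,N]$, and let $G=\sum_v|F(v)|^2$. The large sieve inequality \cite[Theorem 7.13]{IK} gives
\begin{equation}\label{LS}
\sum_{r\leq Q}\ \sumstar_{\chi\bmod r}|S(F,\chi)|^2\ll(N+Q^2)G.
\end{equation}
By Huxley's large values theorem \cite[Theorem 9.18]{IK}, the number of primitive characters of conductor at most $Q$ with $|S(F,\chi)|\geq Z$ is
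\begin{equation}\label{Hux}
\ll\left(GNZ^{-2}+G^3NQ^2Z^{-6}\right)(\log 2NQ)^{O(1)}.
\end{equation}

For a character $\chi$ modulo $q$, let $\tau(\chi,v)=\sum_{a\bmod q}\chi(a)e(av/q)$.

\begin{lemma}\label{gauss}
Let $\chi$ modulo $q=rk$ be induced by the primitive character $\chi_1$ modulo $r$. Then
\[
\tau(\chi,v)=\tau(\chi_1,1)\sum_{d\mid(k,v)}d\,\mu(k/d)\chi_1(k/d)\overline{\chi_1}(v/d).
\]
\end{lemma}

\begin{proof}
We have $\chi(a)=\chi_1(a)\sum_{\ell\mid(a,k)}\mu(\ell)$. With $d=k/\ell$, this gives
\[
\tau(\chi,v)=\sum_{d\mid k}\mu(k/d)\chi_1(k/d)\sum_{a\bmod rd}\chi_1(a)e\left(\frac{av}{rd}\right).
\]
The inner sum is $d\,\overline{\chi_1}(v/d)\tau(\chi_1,1)$ if $d\mid v$, and zero otherwise.
\end{proof}

For $(a,q)=1$, the quadratic Gauss sum $G(a,q)=\sum_{x\bmod q}e(ax^2/q)$ has absolute value at most $\sqrt{2q}$. We define
\[
s_q(n)=\sumstar_{a\bmod q}\frac{G(a,q)}{q}\,e\left(-\frac{an}q\right).
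\]
Then $\sum_{\ell\mid q}s_\ell(n)$ is the number of solutions of $x^2\equiv n\pmod q$. Hence $s_q(n)$ is multiplicative in $q$, and $s_2(n)=0$. For odd primes $p$, we have
\begin{equation}\label{sq}
s_p(n)=\leg np,\qquad s_{p^j}(n)=0\quad(j\geq2,\ p\nmid n).
\end{equation}
In all cases, $|s_q(n)|\leq\phi(q)\sqrt{2/q}$.

Finally, let $\omega(u)$ be Buchstab's function. Uniformly for $u=\log x/\log z\in[3/2,10]$, the number of integers up to $x$ with no prime factor below $z$ is
\begin{equation}\label{buchstab}
(\omega(u)+o(1))\frac{x}{\log z}
\end{equation}
as $z\to\infty$ \cite[Theorem 7.11]{MV}. We have $\omega(u)\leq0.6$ for $u\geq5/3$. Indeed, $\omega(u)=1/u$ on $[1,2]$, we have $\omega(u)=(1+\log(u-1))/u<0.57$ on $[2,3]$, and the bound propagates by $(u\omega(u))'=\omega(u-1)$.

\section{Overview of the proofs}

We take $\vartheta=8/17$ for Theorem \ref{main} and $\vartheta=9/20$ for Theorem \ref{asymp}. Put
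\begin{equation}\label{parameters}
P=X^{\vartheta-\epsilon},\qquad z=X^{2-4\vartheta+\epsilon},\qquad U=X^{\vartheta/2},\qquad\kappa=\frac{1-\Theta}{10}.
\end{equation}
We call an integer \emph{rough} if it has no prime factor below $z$. We denote by $\rho$ the indicator function of the rough integers, so that $\rho(1)=1$. Since $z>X^{2/17}$, a rough integer of size $O(X)$ has at most $8$ prime factors, and $z^{\Theta-1}(\log X)^{O(1)}=o(X^{-\kappa})$.

Fix a smooth function $\psi\geq0$, supported in $[1/2,2]$, with $\sum_{j\in\mathbb Z}\psi(x/2^j)=1$ for $x>0$. For $B>0$, let $g_B(b)=\rho(b)\psi(b/B)$. A \emph{block} is a function
\[
g=g_{B_1}*\dots*g_{B_k},\qquad1\leq k\leq8.
\]
It is supported on rough integers, and it is bounded on integers of size $O(X)$. We call the block \emph{admissible} if some $B_i$ exceeds $U$. Both theorems follow from the next result.

\begin{prop}\label{key}
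Fix $w,V\in C_c^\infty(0,\infty)$. Let $W(u)=w(u/X)/(2\sqrt u)$ for $u>0$, and $W(u)=0$ otherwise. Uniformly for admissible blocks $g$, all but $O(X^{1-\vartheta+2\epsilon})$ non-squares $n\in[X,2X]$ satisfy
\[
\sum_{\substack{m,v\geq1\\m^2+v=n}}w\left(\frac{m^2}X\right)V\left(\frac vX\right)g(v)=\sing(n)\sum_vW(n-v)V\left(\frac vX\right)g(v)+O(X^{1/2-\delta}).
\]
\end{prop}

Let us describe the proof. We write $F(v)=V(v/X)g(v)$. At the cost of about $X/P$ exceptions, we may replace the squares by their major arc approximation with denominators $q\leq P$. We then replace each $\widehat F(a/q)$ by the mean
\[
m_q=\frac1{\phi(q)}\sumstar_{a\bmod q}\widehat F(a/q).
\]
These means produce the singular series. On average over any set of at least $P$ values of $n$, the error is $\lessapprox(\Delta/X)^{1/2}$, where
\begin{equation}\label{Delta}
\Delta=\sum_{q\leq P}\ \sumstar_{a\bmod q}\bigl|\widehat F(a/q)-m_q\bigr|^2.
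\end{equation}
The large sieve gives $\Delta\ll X^2$, which just fails. In Section \ref{characters}, we prove that $\Delta\ll X^{2-\delta}$. Proposition \ref{key} is deduced in Section \ref{squares}.

\section{The character sums attached to a block}\label{characters}

In this section, $V$ is a smooth complex-valued function supported in a fixed compact subset of $(0,\infty)$. We assume that $\|V\|_{C^N}\leq1$, where $N$ is large in terms of $\epsilon_0$. We let $d\leq P$ be a rough integer, so that $d=1$ or $d\geq z$, and we put
\[
Y=X/d,\qquad Q=P/d,\qquad\nu=1-2\vartheta+2\epsilon.
\]
Then $Y\geq X^{1/2}$ and $Y/Q^2=dX^\nu$. Also $z=X^{2\nu-3\epsilon}$.

\subsection{Individual characters}

\begin{lemma}\label{pointwise}
Let $g$ be a block, and let $\chi$ be a non-principal character of modulus at most $X^2$. For any $D\geq1$, both
\[
\sum_vV(v/Y)g(v)\chi(v)\qquad\text{and}\qquad\sum_vV(v/Y)g(v)\sum_{\substack{\ell\mid v\\1<\ell\leq D}}\chi(\ell)
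\]
are $O(Yz^{\Theta-1}\log^2X)$.
\end{lemma}

\begin{proof}
The $v$ that are not square-free contribute $O(Y/z)$. For the others, write each variable in the convolution $g$ as an ordered product of $j\geq0$ primes, with weight $1/j!$. Then $v$ is a product of between $1$ and $8$ primes, all at least $z$. The character is evaluated at the product over a non-empty subset of them. We fix the numbers $j$ and the subset, which can be done in $O(1)$ ways. We then drop the condition that the primes are distinct, again with an error $O(Y/z)$.

Choose one prime $p$ from the subset and fix all the other primes. Let $v_0$ be their product. Then $p$ runs over an interval contained in $[z,O(Y/v_0)]$, with a bounded weight of bounded variation. By \eqref{primes}, the sum over $p$ is $\ll(Y/v_0)z^{\Theta-1}\log^2X$. The sum of $1/v_0$ over the other primes is $O(1)$.
\end{proof}

\subsection{A truncated mean square}

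For a function $F$ supported on integers of size $O(Y)$, we define
\[
\|F\|^2=\sum_{1<r\leq Q}\ \sumstar_{\chi\bmod r}\min\left\{\frac{|S(F,\chi)|}{Y},X^{-\kappa}\right\}^2.
\]
This is not a norm, but it satisfies $\|F+F'\|\leq\|F\|+\|F'\|$. By \eqref{LS}, if $F\lessapprox1$ is supported on $O(Y/y)$ integers, then
\begin{equation}\label{sparse}
\|F\|\lessapprox y^{-1/2}.
\end{equation}

We will separate variables as follows. After a dyadic partition, we have $O(1)$ variables $n_i\asymp N_i$. They are weighted by a function of the ratios $n_i/N_i$ whose derivatives up to order $N$ are bounded. We multiply this function by a smooth cutoff and expand it into a Fourier series in the $\log(n_i/N_i)$. Up to an error $O(X^{-10})$, it becomes a sum of $\lessapprox1$ terms $c\prod_in_i^{it_i}$, with $c\ll1$ and $|t_i|\leq X^{\epsilon_0}$.

\subsection{A long smooth factor}

\begin{lemma}\label{typeI}
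Let $\beta(c)=\psi(c/C)c^{it}$, where $|t|\leq X^{\epsilon_0}$ and $C\gg Q^{1/2}X^{\epsilon/8}$. Let $\alpha\lessapprox1$ be supported on integers of size $O(Y/C)$. Then $\|\alpha*\beta\|\ll X^{-\delta}$.
\end{lemma}

\begin{proof}
We may restrict to conductors $Q'/2<r\leq Q'$, where $Q'\leq Q$. Let $\Psi$ be the Fourier transform of $\psi(x)x^{it}$. Poisson summation gives
\[
|S(\beta,\chi)|=\frac C{\sqrt r}\Bigl|\sum_{h\neq0}\overline\chi(h)\Psi(hC/r)\Bigr|.
\]
The terms with $|h|>H=X^{2\epsilon_0}Q'/C$ are negligible. We apply Mellin inversion to $\Psi(\pm x)$ on the line $\re(s)=\epsilon_0$, and conjugate the sum over $h$. Up to a negligible error, this gives
\[
|S(\beta,\chi)|\lessapprox\frac C{\sqrt{Q'}}\int_{-\infty}^\infty\Bigl|\sum_{1\leq h\leq H}\chi(h)h^{-\epsilon_0+i\xi}\Bigr|k(\xi)\,d\xi,
\]
where $k\geq0$ does not depend on $\chi$, and $\int k\lessapprox1$.

The product of the sum over $h$ with $S(\alpha,\chi)$ has coefficients $\lessapprox1$ and length $\lessapprox YQ'/C^2$. By Cauchy's inequality and \eqref{LS}, these conductors contribute
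\[
\lessapprox\frac{C^2}{Y^2Q'}\left(Q^2+\frac{YQ'}{C^2}\right)\frac{YQ'}{C^2}\ll X^{-\nu}+X^{-\epsilon/4}
\]
to $\|\alpha*\beta\|^2$.
\end{proof}

\subsection{A short factor}

\begin{lemma}\label{typeII}
Let $\eta>0$. Let $\alpha,\beta\lessapprox1$ be supported on integers of size $\asymp A$ and $\asymp B$ respectively, where $AB\asymp Y$ and
\[
X^\eta\ll B\ll\max\{z,Y/Q^2\}.
\]
Then $\|\alpha*\beta\|\ll X^{-\delta}$, where $\delta>0$ depends only on $\epsilon$ and $\eta$.
\end{lemma}

\begin{proof}
Write $A=X^a$, $B=X^b$ and $Q^2=X^h$. The characters with $|S(\alpha,\chi)|\leq A/X$ or $|S(\beta,\chi)|\leq B/X$ contribute $\lessapprox X^{-1}$ to $\|\alpha*\beta\|^2$. We split the others into $O(\log^2X)$ classes on which
\[
|S(\alpha,\chi)|^2\asymp A^2X^{-u_1},\qquad|S(\beta,\chi)|^2\asymp B^2X^{-u_2}.
\]
A class with $X^\gamma$ elements contributes $\ll X^{\gamma-\max\{u_1+u_2,2\kappa\}}$. Let $J=\lceil2/\eta\rceil$ and $\delta_1=\min\{\epsilon/2,\kappa/(2J)\}$. It suffices to rule out
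\begin{equation}\label{assume}
\gamma>\max\{u_1+u_2,2\kappa\}-\delta_1.
\end{equation}

In the rest of the proof, we omit terms $O(\epsilon_0)$ from the inequalities. We apply \eqref{LS} to $\alpha$ and to the convolution powers $\beta^{*j}$ with $1\leq j\leq J$, and we apply \eqref{Hux} to $\alpha$. This gives
\begin{align}
\gamma&\leq u_1+\max\{h-a,0\},\label{one}\\
\gamma&\leq ju_2+\max\{h-jb,0\},\label{two}\\
\gamma&\leq\max\{u_1,\ h-2a+3u_1\}.\label{three}
\end{align}

Suppose that \eqref{assume} holds. Taking $j=J$ in \eqref{two}, we get $u_2\geq\kappa/J$, and so $\gamma>u_1+\delta_1$. By \eqref{one}, we then have $h>a+\delta_1$. Thus $B$ exceeds $Y/Q^2$ by a power of $X$. This is impossible if $d>1$, because then $Y/Q^2\geq z$. So $d=1$, and
\[
a=1-b,\qquad h=1-\nu,\qquad b\leq2\nu-3\epsilon.
\]

Put $\theta=u_2/b$. By \eqref{assume} and \eqref{one}, we have $u_2\leq b-\nu+\delta_1\leq b/2-\epsilon$, so $0<\theta<1/2$. Since $\gamma>u_1+\delta_1$, the maximum in \eqref{three} is attained by its second term. Together with \eqref{assume}, this gives $2u_1>u_2+1+\nu-2b-\delta_1$. Using \eqref{assume} again, we find that
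\begin{equation}\label{four}
\gamma>\frac{1+\nu-2b+3\theta b}{2}-\frac{3\delta_1}2.
\end{equation}
On the other hand, there is a $j$ with $1\leq j\leq J$ and $h-\theta b\leq jb<h+(1-\theta)b$. For this $j$, \eqref{two} gives
\begin{equation}\label{five}
\gamma\leq\theta h+\theta(1-\theta)b\leq\theta h+b/4.
\end{equation}
We compare \eqref{four} and \eqref{five}, and use $h>3b/2$ and $\theta<1/2$. This gives
\[
\frac{1+\nu}2-\frac{5b}4-\frac{3\delta_1}2<\theta\left(h-\frac{3b}2\right)<\frac{1-\nu}2-\frac{3b}4.
\]
Hence $\nu-b/2<3\delta_1/2\leq3\epsilon/4$, which contradicts $b\leq2\nu-3\epsilon$.
\end{proof}

\subsection{A long rough factor}

\begin{lemma}\label{rough}
Let $B\geq Q^{1/2}X^{\epsilon/4}$ and $\alpha\lessapprox1$. Let $F(v)=V(v/Y)(\alpha*g_B)(v)$. Then $\|F\|\ll X^{-\delta}$.
\end{lemma}

\begin{proof}
Let $\delta_2$ be the exponent that Lemma \ref{typeII} gives for $\eta=\epsilon/8$. Put $D=X^{\epsilon/8}$ and $y=X^{\min\{\delta_2/2,\,\epsilon/8\}}$. Let $\mu_y$ be the restriction of $\mu$ to the integers whose prime factors are all below $y$. Then $\rho_y=1*\mu_y$ is the indicator function of the integers with no prime factor below $y$.

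Define $\pi(p^j)=1/j$ for $y\leq p<z$ and $j\geq1$, and $\pi=0$ elsewhere. Comparing Euler products, we have
\[
\rho=\rho_y*\sum_{i\geq0}\frac{(-1)^i}{i!}\pi^{*i}=\rho_y+\pi*\beta',
\]
where $\beta'$ is bounded on integers of size $O(X)$. Write $\pi=\pi_1+\pi_2$, where $\pi_1$ is supported on primes and $\pi_2$ on higher prime powers.

Next, let $\ell>D$ be in the support of $\mu_y$. Multiply its prime factors in increasing order, and let $p$ be the one at which the product first exceeds $D$. This writes $\ell$ uniquely as $\ell_1\ell_2$, where $D<\ell_1\leq Dp$, the largest prime factor of $\ell_1$ is $p$, and all prime factors of $\ell_2$ lie in $(p,y)$. For a fixed $p$, the conditions on $\ell_1$ and $\ell_2$ are independent. Therefore
\begin{equation}\label{decomp}
\rho=1*(\mu_y1_{[1,D]})+\sum_{p<y}\beta_p*\beta_p'+\pi_1*\beta'+\pi_2*\beta',
\end{equation}
where $\beta_p,\beta'_p\lessapprox1$ and $\beta_p$ is supported on $(D,Dy]$.

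We insert \eqref{decomp} into $g_B$. The last term gives a function supported on multiples of squares of primes $p\geq y$. It contributes $\lessapprox y^{-1/2}$ to $\|F\|$, by \eqref{sparse}. In the other terms, we apply the smooth dyadic partition to each variable and separate the variables.

In the first term, the variable with coefficient $1$ has size $\gg B/D\geq Q^{1/2}X^{\epsilon/8}$, so Lemma \ref{typeI} applies. The second term contributes $\lessapprox yX^{-\delta_2}\leq X^{-\delta_2/2}$, by Lemma \ref{typeII} with the short factor $\beta_p$. For the third term, we use Lemma \ref{typeII} with the short factor $\pi_1$, which is supported on $[y,z)$.
\end{proof}

\subsection{Bounding the variance $\Delta$}

\begin{prop}\label{variance}
Let $g$ be an admissible block, and let $F(v)=V(v/X)g(v)$. Then the quantity \eqref{Delta} satisfies $\Delta\ll X^{2-\delta}$.
\end{prop}

\begin{proof}
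By orthogonality of the characters modulo $q$,
\[
\Delta=\sum_{q\leq P}\frac1{\phi(q)}\sum_{\substack{\chi\bmod q\\\chi\neq\chi_0}}\Bigl|\sum_vF(v)\tau(\chi,v)\Bigr|^2.
\]
Let $F_d(v)=F(dv)$. By Lemma \ref{gauss} and Cauchy's inequality,
\begin{equation}\label{reduce}
\begin{aligned}
\Delta&\lessapprox\sum_{\substack{rk\leq P\\r>1}}\frac1k\sum_{d\mid k}d^2\sumstar_{\chi\bmod r}|S(F_d,\chi)|^2\\
&\lessapprox\sum_{d\leq P}d\sum_{1<r\leq P/d}\ \sumstar_{\chi\bmod r}|S(F_d,\chi)|^2.
\end{aligned}
\end{equation}
Only rough $d$ contribute. If $g=g_{B_1}*\dots*g_{B_k}$ and $(v,d)=1$, then
\begin{equation}\label{Fd}
F_d(v)=\sum_{d_1\cdots d_k=d}V(v/Y)\,(g_{B_1/d_1}*\dots*g_{B_k/d_k})(v).
\end{equation}
This sum has $O(1)$ terms. The two sides of \eqref{Fd} are bounded, and they differ for only $O(Y/z)$ values of $v$. By Lemma \ref{pointwise}, we therefore have $|S(F_d,\chi)|\leq YX^{-\kappa}$ for every character in \eqref{reduce}. So the inner double sum in the last line of \eqref{reduce} equals $(X/d)^2\|F_d\|^2$. It remains to prove that $\|F_d\|\ll X^{-\delta}$.

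If $d=1$, this follows from Lemma \ref{rough}, because some $B_i$ exceeds $U=P^{1/2}X^{\epsilon/2}$.

Let $d\geq z$. By \eqref{sparse}, it suffices to bound one non-zero term on the right of \eqref{Fd}. The largest of its scales $B_i/d_i$, say $B$, is $\gg Y^{1/8}\geq X^{1/16}$. If $B\geq Q^{1/2}X^{\epsilon/4}$, we use Lemma \ref{rough}. Otherwise $B\leq Y/Q^2$, because
\[
Y/Q^{5/2}\geq Xz^{3/2}P^{-5/2}=X^{4-17\vartheta/2+4\epsilon}\geq X^{4\epsilon}.
\]
In this case, we separate the variables and use Lemma \ref{typeII}.
\end{proof}

\section{The sum over the squares}\label{squares}

In this section, we prove Proposition \ref{key}. We keep the notation $F(v)=V(v/X)g(v)$.

\subsection{Approximating the squares}

Let
\[
\mathcal T(\alpha)=\sum_{m\geq1}w(m^2/X)e(\alpha m^2),\qquad M(u)=W(u)\sum_{q\leq P}s_q(u).
\]

\begin{lemma}\label{minor}
For all real $\alpha$, we have $\mathcal T(\alpha)-\widehat M(\alpha)\ll(X/P)^{1/2}$.
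\end{lemma}

\begin{proof}
By the definition of $s_q$,
\[
\widehat M(\alpha)=\sum_{q\leq P}\ \sumstar_{a\bmod q}\frac{G(a,q)}q\,\widehat W\left(\alpha-\frac aq\right).
\]
Poisson summation gives $\widehat W(\beta)\ll_A X^{1/2}(1+X|\beta|)^{-A}$ for $|\beta|\leq1/2$.

Write $\alpha=a/q+\beta$, with $(a,q)=1$, $q\leq X^{1/2}$ and $|\beta|\leq q^{-1}X^{-1/2}$. Every other fraction with denominator at most $P$ is at distance at least $(2PX^{1/2})^{-1}$ from $\alpha$, so its contribution to $\widehat M(\alpha)$ is negligible. By \cite[Theorem 4.1]{Vau} and partial summation,
\[
\mathcal T(\alpha)-\frac{G(a,q)}q\widehat W(\beta)\lessapprox q^{1/2}(1+X|\beta|)^{1/2}\ll X^{1/4}.
\]
This proves the lemma if $q\leq P$. If $q>P$, then $q^{-1}G(a,q)\widehat W(\beta)\ll(X/P)^{1/2}$, and the lemma follows again.
\end{proof}

Let $r(n)$ be the left-hand side in Proposition \ref{key}, and let $r_1(n)=\sum_vM(n-v)F(v)$. By Parseval's identity and Lemma \ref{minor}, we have $\sum_n|r(n)-r_1(n)|^2\ll X^2/P$. Hence
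\begin{equation}\label{rr}
|r(n)-r_1(n)|\leq X^{1/2-\epsilon/2}
\end{equation}
for all but $O(X^{1-\vartheta+2\epsilon})$ integers $n$.

By Fourier inversion, $W(u)=X^{-1/2}\int k(\xi)e(\xi u/X)\,d\xi$ for a fixed Schwartz function $k$. Let $F_\xi(v)=F(v)e(-\xi v/X)$. Then
\begin{equation}\label{r1}
r_1(n)=X^{-1/2}\int_{-\infty}^\infty k(\xi)e(\xi n/X)\bigl(T_0(n;F_\xi)+T_1(n;F_\xi)\bigr)\,d\xi,
\end{equation}
where
\begin{align*}
T_0(n;F)&=\sum_{q\leq P}s_q(n)m_q,\\
T_1(n;F)&=\sum_{q\leq P}\ \sumstar_{a\bmod q}\frac{G(a,q)}q\,e\left(-\frac{an}q\right)\bigl(\widehat F(a/q)-m_q\bigr).
\end{align*}
In the next two lemmas, we assume that $\|V\|_{C^N}\leq1$. Both $T_0$ and $T_1$ are linear in $V$. The lemmas therefore apply to $F_\xi$ with a loss of a factor $O((1+|\xi|)^N)$, which is harmless in \eqref{r1}.

\subsection{The singular series}

\begin{lemma}\label{T0}
If $n\in[X,2X]$ is not a square, then $T_0(n;F)=\sing(n)\sum_vF(v)+O(X^{1-\kappa})$.
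\end{lemma}

\begin{proof}
The usual formula for the Ramanujan sum gives
\[
m_q=\frac1{\phi(q)}\sum_{dk=q}d\,\mu(k)\sum_{d\mid v}F(v).
\]
Only rough $d$ contribute, and $q$ has $O(1)$ rough divisors. So $m_q\ll X/\phi(q)$.

First consider the $q$ that are divisible by $p^2$ for some prime $p\geq z$. By \eqref{sq}, we may assume that $p\mid n$. For every prime $p$, we have $\sum_{j\geq1}|s_{p^j}(n)|/\phi(p^j)\ll1/p$. Hence these $q$ contribute
\[
\ll X(\log X)^{O(1)}\sum_{p\mid n,\ p\geq z}\frac1p\lessapprox\frac Xz.
\]

The other $q$ with $m_q\neq0$ are square-free. They contribute
\[
\sum_{\substack{k\leq P\\k\ \mathrm{odd}}}\frac{\mu(k)}{\phi(k)}\leg nk\sum_{\substack{d\leq P/k\\(d,2k)=1}}\frac{\mu^2(d)\,d}{\phi(d)}\leg{4n}d\sum_{d\mid v}F(v).
\]
Since $d$ is rough, we may remove the condition $(d,2k)=1$ and the factor $\mu^2(d)d/\phi(d)$ with an error $\lessapprox X/z$. The terms with $d>1$ then contribute $O(X^{1-\kappa})$, by the second estimate of Lemma \ref{pointwise} with $Y=X$. The terms with $d=1$ give the main term, by Lemma \ref{series}.
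\end{proof}

\subsection{The remainder on a sparse set}

\begin{lemma}\label{T1}
Let $\mathcal E$ be a set of at least $P$ integers in $[X,2X]$. Then
\[
\sum_{n\in\mathcal E}|T_1(n;F)|\ll|\mathcal E|X^{1-\delta}.
\]
\end{lemma}

\begin{proof}
The sum equals $\sum_{n\in\mathcal E}c_nT_1(n;F)$ for some $c_n$ with $|c_n|=1$. By Cauchy's inequality and $|G(a,q)|^2\leq2q$, its square is at most
\[
\Delta\sum_{q\leq P}\frac2q\sum_{a\bmod q}\Bigl|\sum_{n\in\mathcal E}c_ne\left(-\frac{an}q\right)\Bigr|^2\leq2\Delta\sum_{n,n'\in\mathcal E}\#\{q\leq P:\ q\mid n-n'\}.
\]
By the divisor bound, this is $\lessapprox\Delta(P|\mathcal E|+|\mathcal E|^2)\ll\Delta|\mathcal E|^2$. Now apply Proposition \ref{variance}.
\end{proof}

Let $I(n)$ be the contribution of $T_1$ to \eqref{r1}. By Lemma \ref{T1}, the mean of $|I(n)|$ over any set of at least $P$ integers in $[X,2X]$ is $O(X^{1/2-\delta})$. Hence fewer than $P$ of these integers satisfy $|I(n)|>X^{1/2-\delta/2}$. Note that $P<X^{1-\vartheta}$.

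If $n$ is not a square, then by Lemma \ref{T0}, the contribution of $T_0$ to \eqref{r1} is
\[
\sing(n)\sum_vW(n-v)F(v)+O(X^{1/2-\kappa}).
\]
Together with \eqref{rr}, this proves Proposition \ref{key}. \qed

\section{Proof of Theorem \ref{main}}\label{proofmain}

By a dyadic decomposition, it suffices to consider $n\in[X,2X]$. The first two subsections apply to both values of $\vartheta$.

\subsection{Linnik's identity}

With $B$ running over powers of $2$, let
\[
\sigma=\sum_{4\leq B\leq U}g_B,\qquad\lambda=\sum_{B>U}g_B.
\]
Then $\sigma+\lambda$ is the indicator function of the rough integers greater than $1$. Since $2U<z^2$, the function $\sigma$ is supported on the primes in $[z,2U]$. The function $\lambda$ is supported on $[U/2,\infty)$, and it agrees with $\rho$ beyond $2U$.

Let $\Pi(p^j)=1/j$ for primes $p\geq z$ and $j\geq1$, and let $\Pi=0$ elsewhere. Taking the logarithm of the Dirichlet series of $\rho$ gives Linnik's identity
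\[
\Pi=\sum_{k\geq1}\frac{(-1)^{k-1}}k(\sigma+\lambda)^{*k}.
\]
From now on, all identities and inequalities between arithmetic functions involving $\Pi$ are for arguments $v\asymp X$. Only $k\leq8$ then contribute, and $\sigma^{*k}(v)=0$ for $k\leq4$. Therefore
\begin{equation}\label{f0}
f_0=\Pi-\frac{\sigma^{*5}}5+\frac{\sigma^{*6}}6-\frac{\sigma^{*7}}7+\frac{\sigma^{*8}}8
=\sum_{k\leq8}\frac{(-1)^{k-1}}k\bigl((\sigma+\lambda)^{*k}-\sigma^{*k}\bigr).
\end{equation}
After expansion, every term on the right contains a factor $\lambda$. So $f_0$ is a linear combination of $O(\log^8X)$ admissible blocks, with bounded coefficients.

\subsection{The main term}

Let $w$ and $V$ take values in $[0,1]$ and be equal to $1$ on $[1/4,2]$. Put
\[
\Omega_n(x)=X^{1/2}W(n-xX)V(x),\qquad I_n=\int_0^\infty\Omega_n(x)\,dx.
\]
The functions $\Omega_n$ are non-negative, and their derivatives are bounded uniformly in $n$. They are supported in a fixed compact subset of $(0,\infty)$, and $I_n\asymp1$. We define
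\[
\mean(f)=\frac{\log X}{XI_n}\sum_v\Omega_n(v/X)f(v).
\]
The prime number theorem gives $\mean(\Pi)=1+o(1)$.

Let $f$ be a linear combination of $O(\log^8X)$ admissible blocks, with bounded coefficients. By Proposition \ref{key}, all but $O(X^{1-\vartheta+3\epsilon})$ non-squares $n\in[X,2X]$ satisfy
\begin{equation}\label{count}
\sum_{m^2+v=n}w\left(\frac{m^2}X\right)V\left(\frac vX\right)f(v)=\sing(n)\frac{X^{1/2}I_n}{\log X}\,\mean(f)+O(X^{1/2-\delta}).
\end{equation}

We also note that $n-m^2=p^j$ with $j\geq2$ for only $O(X^{1/3})$ values of $m$. For $j\geq3$, this follows by counting prime powers. For $j=2$, it follows from the divisor bound for sums of two squares.

\subsection{A minorant}

Now let $\vartheta=8/17$. The function $\sigma*\sigma$ is at most $2$, and it is supported on rough integers of size at least $z^2$. Thus $\sigma*\sigma\leq2\lambda$. By \eqref{f0}, the function
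\[
f=f_0-\frac13\,\sigma^{*4}*\lambda-\frac14\,\sigma^{*6}*\lambda
\]
satisfies $f\leq\Pi$. It is again a combination of admissible blocks, so \eqref{count} applies to it. It remains to bound $\mean(f)$ from below.

By Mertens' theorem,
\[
\sum_b\frac{\sigma(b)}b\leq\sum_{z\leq p\leq z^2}\frac1p=\log2+o(1).
\]
We have $\sigma^{*k}(v)\log v=k\sum_{ap=v}\sigma^{*(k-1)}(a)\sigma(p)\log p$. Here only $a\ll X/z$ contribute. We use $\sigma(p)\leq1$ and sum over $p$ by the prime number theorem, which gives
\begin{equation}\label{m1}
\frac1k\mean(\sigma^{*k})\leq(\log2)^{k-1}+o(1).
\end{equation}

Next, every $b\ll X$ in the support of $\lambda$ satisfies $1.9\leq\log b/\log z\leq9$. Since $\lambda\leq\rho$, partial summation and \eqref{buchstab} give, uniformly in $a$,
\[
\sum_b\lambda(b)\Omega_n(ab/X)\leq(0.6+o(1))\frac{XI_n}{a\log z}.
\]
As $\log X/\log z\leq17/2$, it follows that
\begin{equation}\label{m2}
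\mean(\sigma^{*k}*\lambda)\leq5.1(\log2)^k+o(1).
\end{equation}

We discard the non-negative terms $\sigma^{*6}/6$ and $\sigma^{*8}/8$ of $f_0$, and apply \eqref{m1} and \eqref{m2}. Since $(\log2)^4<0.231$ and $(\log2)^6<0.111$, we obtain
\[
\mean(f)\geq1-2.7(\log2)^4-2.275(\log2)^6-o(1)>0.12.
\]

Because $f\leq\Pi$, the left-hand side of \eqref{count} is at most $R(n)+O(X^{1/3})$. By \eqref{product}, the main term in \eqref{count} dominates both error terms. Hence
\[
R(n)\gg\sing(n)\frac{X^{1/2}}{\log X}
\]
for all but $O(X^{9/17+3\epsilon})$ non-squares $n\in[X,2X]$. There are $O(X^{1/2})$ squares in this interval, and $\epsilon$ is arbitrary, so the theorem follows. \qed

\section{Proof of Theorem \ref{asymp}}

We take $\vartheta=9/20$ and keep the notation of Section \ref{proofmain}. Now $z=X^{1/5+\epsilon}$, so $\sigma^{*k}(v)=0$ for $k\geq5$ and $v\asymp X$. Thus $f_0=\Pi$ in \eqref{f0}, and \eqref{count} holds with $f=\Pi$.

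Let $0<\eta_1<1/4$, and choose $w$ and $V$ to be equal to $1$ on $[\eta_1,2]$. Then
\[
X^{1/2}I_n=\sqrt n+O\bigl((\eta_1X)^{1/2}\bigr).
\]

The $m<\sqrt n$ that do not have weight $1$ in \eqref{count} lie in two intervals of length $O((\eta_1X)^{1/2})$. For an odd prime $p$, the congruence $m^2\equiv n\pmod p$ has $1+\leg np$ solutions. By an upper bound sieve and \eqref{product}, the number of $m$ in these intervals for which $n-m^2$ is prime is
\[
\ll(\eta_1X)^{1/2}\prod_{2<p\leq X^{1/10}}\left(1-\frac1p\left(1+\leg np\right)\right)+X^{1/3}\ll\eta_1^{1/2}\,\sing(n)\frac{X^{1/2}}{\log X}.
\]
The implied constants are absolute once $X$ is large in terms of $\eta_1$.

It follows that
\[
R(n)=\bigl(1+O(\eta_1^{1/2})+o(1)\bigr)\,\sing(n)\frac{\sqrt n}{\log n}
\]
for all but $O_{\epsilon,\eta_1}(X^{11/20+3\epsilon})$ non-squares $n\in[X,2X]$. We choose $\eta_1$ small in terms of $\eta$ and sum over dyadic intervals to finish the proof. \qed

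\end{document}
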